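# Z/2 harmonic spinors with prescribed branch set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every mod 2 null-homologous link in a closed oriented 3-manifold, and every characteristic surface in a closed oriented 4-manifold, is the branch set of a non-degenerate $\mathbb Z/2$ harmonic spinor for some smooth metric. The homological conditions are necessary, and no auxiliary connection or potential is used. We also construct, on every closed oriented 3-manifold, a smooth metric and a $\mathbb Z/2$ harmonic spinor that branches along infinitely many circles accumulating on a Cantor set of positive length.

## 1. Introduction

Portmann, Sok and Solovej [PSS] study Dirac operators whose magnetic field is concentrated on a link. Such a field acts only through a phase jump across a Seifert surface. They construct zero modes in two steps. A zero mode is first found for an idealized operator, which lies outside the class of interest but is easier to handle. That operator is then shown to be a limit of admissible ones, in a sense strong enough for the zero mode to survive.

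At flux $\pi$ the jump is a sign, and the zero modes of the minimal operator of [PSS] are the $\mathbb Z/2$ harmonic spinors of gauge theory. Here we determine, with the metric as the unknown, which submanifolds are branch sets of such spinors. Part of the argument has a similar two-step shape.

### 1.1. Overview

The $\mathbb Z/2$ harmonic spinors were introduced by Taubes [T1]. They describe limits of divergent sequences of solutions to the Seiberg–Witten equations with several spinors, in dimensions three [HW] and four [T2]. Two basic questions are which branch sets occur, and how regular a branch set must be.

Existence is delicate because the problem is overdetermined. For a fixed smooth branch set, the Dirac operator on spinors of finite energy has an infinite-dimensional cokernel [Ta, P]; see also [PSS, Appendix B]. The index and spectral flow arguments which produce ordinary harmonic spinors [Hi, B] are therefore not enough.

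Doan and Walpuski [DW] proved existence on 3-manifolds with $b_1>1$, allowing an auxiliary connection and without control of the branch set. Explicit examples are given in [HMT1]. The strongest existence result we know is that of He and Parker [HP]: every closed 3-manifold carries examples with infinitely many different links, obtained by gluing Seifert fibred pieces. We know of no earlier result for an arbitrary link or surface. For $\mathbb Z/2$ harmonic *one-forms* there are knot-theoretic obstructions [Ha].

As for regularity, the zero set has Hausdorff codimension at least two [T1] and is rectifiable [Z]. Conical singularities on $\mathbb R^3$ were found in [TW], and an index theory for branching along graphs is developed in [HMT2]. To our knowledge it was open whether a branch set in dimension three must be a finite graph. Fractal singular sets are known for minimal submanifolds in smooth metrics [Si, L].

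Several of our tools are borrowed.

- The description of three-dimensional spinors by divergence-free frames is explained in [Sa].
- The flexibility of such frames, and the inversion of underdetermined operators by differential operators, are due to Gromov [G].
- Gluing in the absence of adjoint solutions is modelled on [C], and Lemma 12(b) adapts an argument of Nomizu [N].
- The helical frames of Section 5.1 appear on the flat torus in [DLV].
- The model in Lemma 11 is due to Yan [Y].

### 1.2. Main results

Let $M$ be a closed, connected, oriented manifold of dimension $n\in\{3,4\}$. Let $Z\subset M$ be closed and nowhere dense, and let $\mathfrak s$ be a spin structure on $M\setminus Z$. Given a smooth metric $g$ on all of $M$, we write $S$ for the spinor bundle of $\mathfrak s$ if $n=3$, and for the positive half-spinor bundle if $n=4$. It has real rank four. If $M$ is spin, $S$ is the usual bundle twisted by a real line bundle on $M\setminus Z$.

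A *$\mathbb Z/2$ harmonic spinor* is a section $\psi\not\equiv0$ of $S$ with
$$
D_g\psi=0,\qquad \int_{M\setminus Z}|\nabla\psi|^2<\infty,
$$
such that $|\psi|$ extends by zero to a Hölder continuous function on $M$. We call $Z$ its *branch set* if $\mathfrak s$ extends to a neighbourhood of no point of $Z$. If $Z$ is a submanifold of codimension two, such an $\mathfrak s$ exists exactly when $[Z]\in H_{n-2}(M;\mathbb Z/2)$ is Poincaré dual to $w_2(M)$. In that case $\psi$ is *non-degenerate* if $|\psi|$ is comparable to $\operatorname{dist}(\cdot,Z)^{1/2}$ near $Z$.

Theorems 7 and 8 show that there is no other obstruction:

> A non-empty closed submanifold $Z\subset M$ of codimension two is the branch set of a non-degenerate $\mathbb Z/2$ harmonic spinor, for some smooth metric, if and only if $[Z]$ is dual to $w_2(M)$.

In particular, every knot and every link in $S^3$ occurs. Theorem 9 shows that a branch set need not be a graph, and that its non-manifold points can have positive length. The metrics depend on $Z$, and nothing is claimed for real-analytic metrics.

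Our idealized operator is $D_g+\gamma(H)$, where $H$ is a three-form supported away from $Z$. It is a limit of Dirac operators of smooth metrics (Theorem 4). In [PSS] zero modes survive the approximation because of the spectral flow, which controls one real condition. Here infinitely many conditions must be met. We preserve the zero mode outside a tube around $Z$, and then glue it exactly to a local model inside the tube (Theorem 6).

**Convention.** Inner products are real, and $\gamma$ denotes Clifford multiplication. A section is *flat* along a set if it vanishes there to infinite order. The letter $r$ denotes the distance to $Z$, or to the $t$-axis in $\mathbb R^3\ni(x,y,t)$.

## 2. Approximation by smooth metrics

### 2.1. Spinors and frames

In an oriented orthonormal frame $(e_a)$ with coframe $(e^a)$,
$$
D_g=\sum_a\gamma_a\Big(e_a+\tfrac12\operatorname{div}e_a\Big)-\tfrac14\,\gamma\Big(\sum_a e^a\wedge de^a\Big). \tag{2.1}
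$$

Let $n=3$. Locally we identify $S$ with the quaternions, and $\gamma_a$ with left multiplication by $\mathbf i_a$, where $(\mathbf i_1,\mathbf i_2,\mathbf i_3)=(\mathbf i,\mathbf j,\mathbf k)$. Right multiplication by quaternions is globally defined and commutes with $D_g$.

A spinor $\psi$ gives three orthogonal vector fields $X_a=\psi\mathbf i_a\bar\psi$ of length $|\psi|^2$. Its *triple* $\omega(\psi)$ consists of the two-forms $\omega_a=\iota_{X_a}\mathrm{vol}$. The triple is unchanged under $\psi\mapsto-\psi$ and under the conformal change $(g,\psi)\mapsto(e^{2f}g,e^{-f}\psi)$.

Call a triple *positive* if it equals $(e^2\wedge e^3,\,e^3\wedge e^1,\,e^1\wedge e^2)$ for an oriented coframe. This condition is open, and the coframe is unique. We put
$$
F(\omega)=\sum_a e^a\wedge de^a .
$$
A nowhere vanishing spinor has a positive triple. Conversely, a positive triple and a positive function $|\psi|$ determine the metric $g=|\psi|^{-2}\sum e^a\otimes e^a$, a spin structure, and $\psi$ up to sign.

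**Lemma 1.** *We have $d\omega_a=2\langle D_g\psi,\psi\mathbf i_a\rangle\mathrm{vol}$, and $F(\omega)=4\langle D_g\psi,\psi\rangle\mathrm{vol}$ where $\psi\neq0$. Hence, where $\psi\ne0$, the triple is closed if and only if $D_g\psi$ is a real multiple of $\psi$. The spinor is harmonic if and only if in addition $F(\omega)=0$.*

*Proof.* The components of $X_a$ are $\langle\gamma_b\psi,\psi\mathbf i_a\rangle$, and taking the divergence gives the first identity. Both sides of the second are conformally invariant, so we may assume $|\psi|=1$. Then $\psi$ is constant in the frame $(X_a)$, and (2.1) applies. ∎

The basic examples live on Euclidean $\mathbb R^3$. For an integer $m\ge1$, put $z=x+\mathbf ky$ and $w=w_1+\mathbf kw_2=z^{m+1}/(m+1)$. The spinor $\psi_m=\bar z^{m/2}$ is harmonic, and its triple is
$$
\omega_1=dw_2\wedge dt,\qquad\omega_2=dt\wedge dw_1,\qquad\omega_3=|z|^m\,dx\wedge dy. \tag{2.2}
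$$

### 2.2. Free solutions

We use one notation for both dimensions.

- If $n=3$, the unknown $\mathsf x$ is a closed positive triple and $\Phi(\mathsf x)=F(\mathsf x)$. For a triple $v$ of one-forms, $\mathbf dv=dv$.
- If $n=4$, the unknown is $\mathsf x=(g,\psi)$ with $\psi$ nowhere zero, and $\Phi(\mathsf x)=D_g\psi$. Spinor bundles of nearby metrics are identified as in [BG]. For a variation $v$ of $\mathsf x$, $\mathbf dv=v$.

Let $L_{\mathsf x}=\Phi'(\mathsf x)\circ\mathbf d$, and let $l$ be its order. A solution of $\Phi(\mathsf x)=0$ is *free at $p$* if, for some $k$, the map on jets
$$
j^{k+l}_p\kappa\longmapsto j^k_p(L_{\mathsf x}^*\kappa) \tag{2.3}
$$
is injective. This property is invariant under diffeomorphisms, constant rescalings, and right multiplication of $\psi$ by a unit quaternion.

The next two propositions are proved in Section 4.3.

**Proposition 2.** *For every $m\geq1$, the solution $\psi_m$ is free wherever $z\ne0$.*

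**Proposition 3.** *Let $n=4$, let $Z$ be a closed embedded surface, and suppose that $\mathfrak s$ extends over no component of $Z$. Every metric on $M$ can be uniformly approximated by smooth metrics for which there is a free harmonic spinor on a punctured neighbourhood of $Z$ with*
$$
C^{-1}r^{1/2}\le|\psi|\le Cr^{1/2},\qquad|\nabla\psi|\le Cr^{-1/2}.
$$

### 2.3. Approximation results

The three statements below are proved in Sections 4.4 and 5.

**Theorem 4.** *Let $H$ be a smooth three-form with compact support in an open subset $O$ of a Riemannian spin manifold. There are smooth metrics $g_j$, equal to $g$ outside $O$ and converging to $g$ uniformly, such that*
$$
D_{g_j}-D_g-\gamma(H)=A_j\circ\nabla+B_j,\qquad\|A_j\|_\infty+\|B_j\|_\infty\to0 .
$$
*The spinor bundles are identified by isometries which are the identity outside $O$.*

**Proposition 5 (Gluing).** *Let $Y$ be a closed connected manifold of dimension $n-1$, and let $\mathsf x_0$ be a free solution on $Y\times[0,1]$. Let $\mathsf x_j$ be solutions converging to $\mathsf x_0$ in $C^\infty$. If $n=3$, assume $\int_Y\mathsf x_j=\int_Y\mathsf x_0$.*

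*Then for large $j$ there are solutions $\tilde{\mathsf x}_j$, converging to $\mathsf x_0$ in $C^\infty$, which agree to infinite order with $\mathsf x_0$ along $Y\times\{0\}$ and with $\mathsf x_j$ along $Y\times\{1\}$.*

For $n=3$ this also glues the pairs $(g,\psi)$. We interpolate $|\psi|$ with a cut-off function, and choose the sign of $\psi$ so that it is close to the limiting spinor.

**Theorem 6 (Removal of the potential).** *Let $Z\subset M$ be a non-empty closed submanifold of codimension two, and let $\mathfrak s$ be any spin structure on $M\setminus Z$. Let $g_0$ be a smooth metric on $M$, let $H$ be a smooth three-form vanishing near $Z$, and suppose that*
$$
(D_{g_0}+\gamma(H))\psi_0=0\quad\text{on }M\setminus Z .
$$
*Assume that $(g_0,\psi_0)$ is free on a punctured neighbourhood of $Z$. If $n=3$, assume also that its triple is exact there.*

*Then there are smooth metrics $g_j$ on $M$ and solutions of $D_{g_j}\psi_j=0$ on $M\setminus Z$ which equal $(g_0,\psi_0)$ on a fixed neighbourhood of $Z$. They converge to $(g_0,\psi_0)$ uniformly, and in $C^\infty_{\rm loc}$ outside any prescribed neighbourhood of $\operatorname{supp}H$.*

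### 2.4. New $\mathbb Z/2$ harmonic spinors

**Theorem 7 (Links).** *Let $n=3$, let $Z=Z_1\cup\dots\cup Z_N$ be a non-empty smooth link, and let $\mathfrak s$ be any spin structure on $M\setminus Z$. Choose integers $m_k\ge1$, with $m_k$ even if and only if $\mathfrak s$ extends over $Z_k$.*

*Then there are a smooth metric on $M$ and a $\mathbb Z/2$ harmonic spinor $\psi$ without zeros on $M\setminus Z$. Near each point of $Z_k$ they are isomorphic to the Euclidean metric and $\psi_{m_k}$. In particular $|\psi|=r^{m_k/2}$ there.*

*Proof. The tubes.* Take the quotient of $\{|z|<1\}\times\mathbb R$ by the screw motion
$$
(z,t)\mapsto(e^{\mathbf k\sigma}z,\,t+1),\qquad\sigma\in\{0,\,2\pi/(m_k+1)\},
$$
and identify it with a tube around $Z_k$ by the coordinates $(e^{-\mathbf k\sigma t}z,t)$. The Euclidean metric and the triple (2.2) descend to the tube. So do the primitives $w_2\,dt$, $-w_1\,dt$ and $|z|^m(x\,dy-y\,dx)/(m+2)$, where $m=m_k$.

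By the parity condition, $\psi_m$ is single-valued along a meridian as a section of $S$. Rotation by $\sigma$ multiplies $\psi_m$ by $e^{\mathbf k(m+1)\sigma/2}$. The two values of $\sigma$ thus give opposite signs along a longitude, and for one of them $\psi_m$ is a section of $S$ on the punctured tube.

Extend the metric to $M$. Since $S^3$ is 2-connected, the spinor extends without zeros to $M\setminus Z$. Its triple is positive, and is exact near $Z$.

*The idealized operator.* We use Gromov's convex integration theorem ([G, §2.4], [EM, Theorem 18.4.1]). An open first-order relation is *ample* if, in each principal affine subspace, every component of the relation has the whole subspace as its convex hull. A formal solution of an ample relation which is holonomic near a closed set is homotopic, relative to that set, to a genuine solution.

Consider the relation "$dv$ is positive" for triples $v$ of one-forms, and view the $dv_a$ as vector fields $X_a$ by means of a volume form. In the principal subspace of a covector $\xi$, the numbers $\xi(X_a)$ are fixed and the other two rows of the matrix $(X_1,X_2,X_3)$ are arbitrary. The relation meets this subspace in the empty set or in the product of $GL^+(2,\mathbb R)$ with a vector space. It is therefore ample.

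So our triple is homotopic, relative to smaller tubes, to an exact positive triple. The homotopy preserves the spin structure. By Lemma 1 we obtain a metric $g_0$ and a nowhere vanishing $\psi_0$ with $(D_{g_0}+V)\psi_0=0$, where $V$ is real and vanishes near $Z$.

Since $V=\gamma(-V\mathrm{vol})$, Proposition 2 and Theorem 6 apply. By uniform convergence, $\psi_j$ has no zeros on $M\setminus Z$ for large $j$. ∎

**Theorem 8 (Surfaces).** *Let $n=4$ and let $Z$ be a non-empty closed embedded surface, possibly disconnected or non-orientable. Let $\mathfrak s$ be a spin structure on $M\setminus Z$ which extends over no component of $Z$.*

*Then every metric on $M$ is a uniform limit of smooth metrics carrying a non-degenerate $\mathbb Z/2$ harmonic spinor with branch set $Z$ and finitely many other zeros.*

*Proof.* Extend the spinor of Proposition 3 to a section $\psi_0$ on $M\setminus Z$ with transverse zeros. By a uniformly small change, make the metric $g_0$ Euclidean near these zeros.

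In suitable frames the Euclidean operator is $\partial_0+\sum\mathbf i_a\partial_a$. It annihilates $c_0x_0+\sum c_ax_a\mathbf i_a$ whenever $c_0=c_1+c_2+c_3$. The choices $(3,1,1,1)$ and $(1,1,1,-1)$ give transverse zeros of both signs. We may therefore arrange, without creating new zeros, that $\psi_0$ is harmonic near each zero.

Where $\psi_0\neq0$, the map $H\mapsto\gamma(H)\psi_0$ is an isomorphism from three-forms to negative spinors. Hence $\gamma(H)\psi_0=-D_{g_0}\psi_0$ defines a smooth form, which vanishes near $Z$ and near the zeros. Apply Theorem 6. The convergence is uniform everywhere and smooth near the transverse zeros, so the zeros remain finite in number. ∎

## 3. A branch set which is not a graph

**Theorem 9.** *Let $n=3$ and let $K$ be a Cantor set contained in a smooth knot in $M$. There are a smooth metric on $M$ and a $\mathbb Z/2$ harmonic spinor with branch set*
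$$
Z=K\cup\bigcup_{i\ge1}E_i .
$$
*The $E_i$ are disjoint smooth circles which accumulate exactly on $K$, and each is a connected component of the zero set.*

Thus neither the branch set nor the zero set is locally connected at any point of $K$, and $K$ may have positive length. The product with a circle gives an example in dimension four.

We break a line of unbranched zeros so as to create isolated zeros, and then open each of these into a small ellipse. Regard a vector field on $\mathbb R^3$ as a spinor with imaginary quaternion values, so that $D\nabla u=-\Delta u$. Put
$$
u_0=\tfrac12(x^2-y^2),\qquad Q_\varepsilon=u_0+\varepsilon\big(\tfrac12r^2-t^2\big),\qquad\mathcal C=\{r<2,\ |t|<3\}.
$$
Note that $\nabla u_0=\psi_2\mathbf i$. The following is proved in Appendix A.

**Proposition 10.** *For small $\varepsilon>0$ there are smooth metrics on $\mathbb R^3$, with smooth harmonic spinors, such that:*

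1. *they equal the Euclidean metric and $\nabla u_0$ outside a compact subset of $\mathcal C$, and converge to this pair in $C^\infty$ as $\varepsilon\to0$;*
2. *they equal the Euclidean metric and $\nabla Q_\varepsilon$ near the origin.*

*Moreover, $\nabla Q_\varepsilon$ is free on $\mathbb R^3\setminus\{0\}$.*

**Lemma 11 ([Y]).** *Let $c_1,c_2>0$. On Euclidean $\mathbb R^3$ there is a two-valued harmonic spinor $\psi_E$ which branches non-degenerately along an ellipse, has no other zeros, and satisfies*
$$
\pm\psi_E=\big(c_1x_1,\;c_2x_2,\;-(c_1+c_2)x_3\big)+O(|x|^{-2})\quad\text{at infinity.}
$$

*Proof.* For $a_1,a_2>0$ and $(\mu,\theta)\in\mathbb R\times S^2$, put $x_j=(a_j^2+\mu^2)^{1/2}\theta_j$ for $j=1,2$, and $x_3=\mu\theta_3$. This is a double cover of $\mathbb R^3$ with involution $(\mu,\theta_3)\mapsto(-\mu,-\theta_3)$. It branches over an ellipse, and near the ellipse the distance to it is comparable to $\mu^2+\theta_3^2$. Define
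$$
\Lambda(\mu)=\prod_{j=1}^2(a_j^2+\mu^2)^{1/2},\qquad I_j=\int_0^\mu\frac{ds}{(a_j^2+s^2)\Lambda(s)}\quad(j=1,2),\qquad I_3=-I_1-I_2-\frac1{\mu\Lambda},
$$
and $\psi_E=(x_1I_1,x_2I_2,x_3I_3)$.

The third component is $-\theta_3\big(\mu(I_1+I_2)+\Lambda^{-1}\big)$. Hence $\psi_E$ is smooth and odd on the cover. It vanishes only at $\mu=\theta_3=0$, and near that circle $|\psi_E|^2$ is comparable to $\mu^2+\theta_3^2$.

Let $a_3=0$ and $p_j=x_j/(a_j^2+\mu^2)$. For $\mu\neq0$ we have $\nabla\mu=p/(\mu|p|^2)$ and $x_jI_j'=p_j/\Lambda$. Therefore
$$
\partial_k(x_jI_j)=I_j\delta_{jk}+\frac{p_jp_k}{\mu\Lambda|p|^2}.
$$
This matrix is symmetric and trace-free, so $\psi_E$ is harmonic.

The expansion at infinity holds with $c_j=I_j(\infty)$. The ratio $c_1/c_2$ tends to $\infty$ as $a_1/a_2\to0$, and to $0$ as $a_1/a_2\to\infty$. Multiplying by a constant, we obtain every pair $(c_1,c_2)$. ∎

*Proof of Theorem 9.* Fix a small $\varepsilon$. Lemma 11, with $(x_1,x_2,x_3)=(y,t,x)$, gives a spinor $\psi_E$ asymptotic to $\nabla Q_\varepsilon$. As $\delta\to0$, the spinors $\delta\psi_E(\cdot/\delta)$ converge to $\nabla Q_\varepsilon$ in $C^\infty$ on a small spherical shell about the origin. All the triples involved have zero integral over the spheres of the shell, by Stokes' theorem and because they tend to zero at the ellipse.

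Proposition 5 therefore inserts a small branching ellipse into the solution of Proposition 10. Choosing first $\varepsilon$ and then $\delta$ small, we make the metric as close to the Euclidean one in $C^\infty$ as we wish.

The $C^{0,1/2}$ norm of $|\psi|$ and the integral of $|\nabla\psi|^2$ on $\mathcal C$ stay bounded. Indeed, outside a ball of radius $R(\varepsilon)$ the gradient of $\psi_E$ is bounded independently of $\varepsilon$. After scaling, that ball contributes $O(\delta^{1/2})$ and $O(\delta^3)$ respectively.

Now apply Theorem 7 to the given knot, with a spin structure of $M$ and $m=2$, and multiply the spinor by $\mathbf i$. Near the knot it is locally $\nabla u_0$. At the midpoint of the $i$-th gap of $K$, place a copy of $\mathcal C$ scaled by a factor $s_i$, so small that its length is less than half that of the gap and it lies in the model tube.

In this copy perform the modification above, rescaled by $\psi\mapsto s_i\psi(\cdot/s_i)$. Choose it so that the metric changes by less than $2^{-i}$ in $C^i$. The resulting metric is smooth on $M$.

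Away from $K$ the modifications are locally finite, so the spinor is harmonic on $M\setminus Z$. On the $i$-th cylinder the Hölder seminorm is $O(s_i^{1/2})$ and the energy is $O(s_i^3)$. We thus have a $\mathbb Z/2$ harmonic spinor. The ellipses $E_i$ accumulate exactly on $K$, so the twisted spin structure extends near no point of $Z$. Each $E_i$ is the only zero set inside its gluing shell, and the spinor does not vanish on that shell. ∎

## 4. Technical results & preparations for the proofs

### 4.1. The adjoint equations

Let $n=3$ and let $\omega$ be a solution. Write $de^a=C_{ab}\omega_b$, with summation over repeated indices. The matrix $C$ is symmetric because $d\omega=0$, and trace-free because $F=0$.

If $\dot e^a=A_{ab}e^b$, then $\dot\omega_b=(\operatorname{tr}A)\omega_b-A_{ab}\omega_a$. For a test function $\kappa$,
$$
\int\kappa\dot F=\int\dot e^a\wedge(2\kappa\,de^a+d\kappa\wedge e^a)=-\int\dot\omega_b\wedge\beta^b,
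$$
where
$$
\beta^b=\big(2\kappa C_{ab}+\epsilon_{abc}\,e_c\kappa\big)e^a. \tag{4.1}
$$
So the equation $L^*\kappa=0$ says that the three forms $\beta^b$ are closed. Its principal part is $\delta_{bc}\Delta\kappa-\partial_b\partial_c\kappa$, which determines the Hessian.

Let $n=4$. By [BG],
$$
L(\dot g,\dot\psi)=D\dot\psi-\tfrac12\dot g_{ab}\gamma_a\nabla_b\psi+\tfrac14\gamma(d\operatorname{tr}\dot g-\operatorname{div}\dot g)\psi .
$$
Integrate by parts and use $D\psi=0$. Up to an automorphism of the target bundle, $L^*\kappa=0$ is the system
$$
D\kappa=0,\qquad\langle\gamma(X)\nabla_X\psi,\kappa\rangle-\langle\gamma(X)\psi,\nabla_X\kappa\rangle=0\quad\text{for all }X. \tag{4.2}
$$
If we write $\kappa=\gamma(W)\psi$, the principal part of the second equation is Killing's equation for the vector field $W$.

In both dimensions we conclude:

$(\ast)$ *The equation $L^*\kappa=0$ and its first derivatives express all second derivatives of $\kappa$ linearly through its 1-jet.*

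### 4.2. Properties of free solutions

**Lemma 12.**

*(a) Injectivity of (2.3) is an open condition on a finite jet of $\mathsf x$, and persists when $k$ increases. Where it holds, $L_{\mathsf x}$ has a right inverse $R_{\mathsf x}$. This is a differential operator whose coefficients are smooth functions of a finite jet of $\mathsf x$.*

*(b) A real-analytic solution on a connected manifold is either free everywhere or free nowhere. In the second case, $L^*\kappa=0$ has a non-zero analytic solution near every point.*

*Proof.* (a) Openness is clear. Persistence follows by applying injectivity first to $\kappa$ and then to its first derivatives. The least-squares left inverse of (2.3) gives an identity
$$
\kappa=\sum_{|\alpha|\le k}G_\alpha\,\partial^\alpha(L_{\mathsf x}^*\kappa), \tag{4.3}
$$
where the $G_\alpha$ are smooth functions of the jet of $\mathsf x$. Taking formal adjoints gives $R_{\mathsf x}$.

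(b) By $(\ast)$, the kernels of (2.3) for $k\ge1$ form a decreasing sequence of subspaces of the space of 1-jets. The sequence stabilizes. So $\mathsf x$ fails to be free at $p$ exactly when there is a non-zero formal power series solution at $p$.

Again by $(\ast)$, the 1-jet of this series is formally parallel for an analytic connection. Radial parallel transport gives an analytic $\kappa$, on any convex coordinate ball containing $p$, with the given Taylor series. Then $L^*\kappa=0$ on that ball, so $\mathsf x$ is free at none of its points. Thus the set of non-free points is open, and by (a) it is closed. ∎

### 4.3. The local models

*Proof of Proposition 2.* Use $(w_1,w_2,t)$ as local coordinates. Put $\rho=|z|^{-m}$, which is a constant multiple of $|w|^{-s}$ with $s=m/(m+1)\in(0,1)$. The coframe of (2.2) is
$$
e^1=\rho^{1/2}dw_1,\qquad e^2=\rho^{1/2}dw_2,\qquad e^3=\rho^{-1/2}dt .
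$$
With $\kappa=\rho f$, formula (4.1) becomes
$$
\beta^1=\partial_2f\,dt-\rho^2f_t\,dw_2,\qquad\beta^2=-\partial_1f\,dt+\rho^2f_t\,dw_1,
$$
$$
\beta^3=\rho^{-1}\big(\partial_1(\rho^2f)\,dw_2-\partial_2(\rho^2f)\,dw_1\big).
$$
If $\beta^1$ and $\beta^2$ are closed, then
$$
\rho^2f_t=c(t),\qquad\partial_1\partial_2f=0,\qquad\partial_1^2f=\partial_2^2f=-c'(t).
$$
Since $\partial_1\partial_2|w|^{2s}\not\equiv0$, the first two equations force $c=0$. Hence $f=f_0+f_1$, with $f_0$ constant and $f_1$ linear in $(w_1,w_2)$.

The equation $d\beta^3=0$ now reads $2f\Delta\rho+3\nabla\rho\cdot\nabla f=0$, that is,
$$
2sf_0+(2s-3)f_1=0 .
$$
So $f=0$, and Lemma 12(b) applies. ∎

**Lemma 13.** *On Euclidean $\mathbb C^2\ni(z,w)$, the positive spinor $f=z^{1/2}w\in\Lambda^{0,0}$ is free wherever $zw\neq0$.*

*Proof.* A negative spinor $\kappa$ is a $(0,1)$-form. Write $\bar\kappa=f\eta$, with $\eta$ of type $(1,0)$. The system (4.2) implies
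$$
\partial(f\eta)=0,\qquad\operatorname{Re}\big(f^2(\nabla_X\eta)(X)\big)=0 .
$$
The part of the second equation of type $(2,0)$ in $X$ is $\partial_a\eta_b+\partial_b\eta_a=0$, with holomorphic derivatives. For analytic $\eta$ this gives
$$
\eta=(a-cw)\,dz+(b+cz)\,dw,
$$
with $a,b,c$ antiholomorphic. The first equation becomes $\frac b{2z}-\frac aw+\frac72c=0$. Treating the holomorphic and antiholomorphic variables as independent, we get $a=b=c=0$. ∎

*Proof of Proposition 3.* We may assume that $Z$ is connected.

*The metric.* Approximate the induced metric by a real-analytic metric $g_Z$. Give the normal bundle a metric connection whose curvature is a constant multiple of the area density. Let $Y$ be the unit circle bundle and $\pm\vartheta$ its connection form. The metric
$$
dr^2+r^2\vartheta^2+g_Z
$$
on the normal bundle is analytic in suitable trivializations. On a thin tube it is uniformly close to the given metric, and we patch the two together.

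Put $\psi=r^{-1/2}\Psi$. By (2.1), the Dirac equation becomes
$$
\partial_r\Psi+\big(r^{-1}D_v+D_h+cr\big)\Psi=0, \tag{4.4}
$$
where $c$ is a real constant. The vertical and horizontal Dirac operators $D_v,D_h$ on $Y$ are symmetric and anticommute, and their sum is elliptic (compare [AB]).

Since $\mathfrak s$ does not extend, $D_v$ has spectrum $\mathbb Z$ on each fibre. Its $(-1)$-eigenspaces form a bundle $\mathcal E\to Z$ of real rank four. A non-zero element of $\mathcal E$ vanishes nowhere on its fibre.

*Exact solutions.* The operator $(D_v+D_h)^2$ commutes with $D_v$ and $D_h$. Let $\mathcal B$ be the space of finite sums of its eigensections in $\ker(D_v+1)$. This space is dense in $C^\infty(Z,\mathcal E)$. For $b\in\mathcal B$ define
$$
\Psi_0=0,\qquad\Psi_1=b,\qquad(k+D_v)\Psi_k=-D_h\Psi_{k-1}-c\Psi_{k-2}\quad(k\ge2).
$$
The recursion takes place in a finite-dimensional space on which $D_v^2=1$. Hence $\sum r^k\Psi_k$ converges and solves (4.4). We obtain an analytic harmonic spinor $\psi_b=r^{1/2}(b+O(r))$.

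Since $\operatorname{rank}\mathcal E>\dim Z$, some $b_0\in\mathcal B$ is nowhere zero. The spinor $\psi_{b_0}$ satisfies the stated bounds.

*Freeness.* Fix $p\in Z$ and oriented complex coordinates $(z,w)$ on $T_pM$, with $z$ normal and $w$ tangent to $Z$. The Euclidean spinor $z^{1/2}$ equals $r^{1/2}b_p$ for some $b_p\in\mathcal E_p$. By density, some $b\in\mathcal B$ has the same 1-jet at $p$ as $wb_p$.

The blow-ups of $\psi_b$ at $p$ converge, smoothly away from $z=0$, to the Euclidean harmonic spinor $z^{1/2}w+r^{3/2}\Psi_2(p)$. Its second term is then harmonic as well. So $(2+D_v)\Psi_2(p)=0$, and $\Psi_2(p)=0$. By Lemmas 13 and 12(a), $\psi_b$ is free at points $q$ arbitrarily close to $p$.

For small $|s|$, the spinors $\psi_{b_0+sb}$ satisfy the stated bounds on a fixed punctured tube. Take $q$ in that tube. The matrix of (2.3) for the system (4.2) and the spinor $\psi_b+s^{-1}\psi_{b_0}$ is affine in $s^{-1}$, and is injective at $s^{-1}=0$. Hence $\psi_{b_0+sb}$ is free at $q$ for all but finitely many $s$. By Lemma 12(b) it is then free on the whole punctured tube. ∎

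### 4.4. Proof of Proposition 5

We use the following form of the Nash–Moser theorem [Ham, Theorem III.1.1.3]. *Let $\mathcal P$ be a smooth tame map from an open subset of a tame Fréchet space to another such space. If its derivative has a smooth tame family of right inverses, then $\mathcal P$ has a smooth local right inverse near every point.*

For a compact manifold with boundary $U$, let $\mathcal F$ denote the smooth sections of a given bundle which are flat along $\partial U$, graded by the $C^k$ norms. This space is tame. Indeed, by Seeley's extension operator it is a tame direct summand of the sections over the double of $U$ (see [Ham, §II.1.3]).

Take $U=Y\times[0,1]$. The map
$$
\mathcal P(\mathsf y,v)=\big(\mathsf y,\ \Phi(\mathsf x_0+\mathsf y+\mathbf dv)-\Phi(\mathsf x_0+\mathsf y)\big)
$$
sends a neighbourhood of zero in $C^\infty\times\mathcal F$ to $C^\infty\times\mathcal F$. It is a nonlinear differential operator, hence smooth tame. Its derivative is triangular, with diagonal entries $\mathrm{Id}$ and $L$. By compactness and Lemma 12(a), the derivative has a right inverse which is a differential operator. This inverse preserves flatness and is smooth tame. So the theorem applies.

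Write $\mathsf x_j=\mathsf x_0+\mathbf d\alpha_j$ with $\alpha_j\to0$ in $C^\infty$. For $n=3$ this follows from the assumption on the integrals, by Hodge theory on $Y$ and integration along $[0,1]$.

Let $\chi$ equal $0$ near $Y\times\{0\}$ and $1$ near $Y\times\{1\}$, and put $\mathsf y_j=\mathbf d(\chi\alpha_j)$. The errors $\Phi(\mathsf x_0+\mathsf y_j)$ lie in $\mathcal F$ and tend to zero. For large $j$ we can therefore solve
$$
\mathcal P(\mathsf y_j,v_j)=\big(\mathsf y_j,\,-\Phi(\mathsf x_0+\mathsf y_j)\big),\qquad v_j\to0 .
$$
Take $\tilde{\mathsf x}_j=\mathsf x_0+\mathsf y_j+\mathbf dv_j$. ∎

## 5. Proof of Theorems 4 & 6

### 5.1. Proof of Theorem 4

Call a three-form *elementary* if it equals $\frac12a^2\,d\phi\wedge e^1\wedge e^2$. Here $a$ is smooth and supported in a small ball in $O$, the function $\phi$ has no critical points there, and $e^1,e^2$ are orthonormal and orthogonal to $d\phi$.

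Let $H$ be elementary, and complete $e_1,e_2$ to an oriented orthonormal frame. On the span of $e_1,e_2$ put
$$
h=\sqrt\varepsilon\,a\,J(\phi/\varepsilon),\qquad J(s)=\begin{pmatrix}\cos s&\sin s\\ \sin s&-\cos s\end{pmatrix},
$$
and put $h=0$ on the orthogonal complement. Declare $\tilde e_b=e^he_b$ orthonormal. The new metric has the same volume form as $g$.

We have $\tilde e_b-e_b=O(\sqrt\varepsilon)$. Since $e_1\phi=e_2\phi=0$, also $\operatorname{div}\tilde e_b-\operatorname{div}e_b=O(\sqrt\varepsilon)$. On the span of $e_1,e_2$,
$$
e^{-h}=\cosh(\sqrt\varepsilon a)-J\sinh(\sqrt\varepsilon a).
$$
The matrix $J'$ is symmetric and $JJ'=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. Therefore
$$
\sum_b\tilde e^b\wedge d\tilde e^b=\sum_be^b\wedge de^b-\frac{2\sinh^2(\sqrt\varepsilon a)}{\varepsilon}\,d\phi\wedge e^1\wedge e^2+O(\sqrt\varepsilon).
$$
By (2.1), this proves the theorem for elementary $H$.

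Every $H$ is a finite sum of elementary forms. Indeed, the forms $\pm d\phi\wedge e^1\wedge e^2$ span $\Lambda^3$ locally. Also, a compactly supported coefficient $c$ equals $\frac14(\chi+c)^2-\frac14(\chi-c)^2$, where $\chi$ is a cut-off equal to $1$ on $\operatorname{supp}c$.

We argue by induction on the number of summands, for all metrics at once. Realize the first summand up to an error $\delta$, by a metric $g'$ within $\delta$ of $g$. In each remaining summand, apply the Gram–Schmidt process for $g'$ to $e^1,e^2$, keeping $d\phi$ fixed. This makes the summand elementary for $g'$ and changes its Clifford action by $O(\delta)$. Apply the induction hypothesis to $g'$, and then let $\delta\to0$. ∎

### 5.2. Proof of Theorem 6

Choose a small neighbourhood $O$ of $\operatorname{supp}H$. Choose a tube $\{r\le4r_0\}$ which is disjoint from $\overline O$ and on which the hypotheses hold. The manifold $X=\{r\ge r_0\}$ is compact and connected. Let $T_1,\dots,T_N$ be its boundary components. Put $P=D_{g_0}+\gamma(H)$ and fix $p>n$.

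*The fluxes.* For $n=3$, let $\chi_k$ be supported in the $k$-th tube, equal to $1$ for $r\le2r_0$ and to $0$ for $r\ge3r_0$. Define
$$
\mathcal Q_{k,a}(\psi)=\int_X\langle\gamma(d\chi_k)\psi,\psi\mathbf i_a\rangle,\qquad2\le k\le N,\quad1\le a\le3 .
$$
If $\omega_a(\psi)$ is closed, this is, up to sign, its integral over a torus parallel to $T_k$. In particular $\mathcal Q(\psi_0)=0$. For $n=4$ the map $\mathcal Q$ is omitted.

*Stability of the zero mode.* We claim that $(P,\mathcal Q'(\psi_0))$ maps $W^{1,p}(X)$ onto $L^p(X)\times\mathbb R^{3(N-1)}$, respectively onto $L^p(X)$ if $n=4$.

Extend $P$ to an operator of the same form on the double of $X$. That operator is Fredholm, so our range has finite codimension and is closed.

Let $(\kappa,q_2,\dots,q_N)$ annihilate the range, where the $q_k$ are imaginary quaternions. Extend $\kappa$ by zero. On the double,
$$
P^*\kappa=2\sum_{k\ge2}\gamma(d\chi_k)\psi_0q_k .
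$$
Hence $\kappa$ is smooth. The operator $PP^*$ has scalar principal symbol, so solutions of $P^*\kappa=0$ have the unique continuation property [A]. If $n=4$, this gives $\kappa=0$ at once.

If $n=3$, it shows that $\kappa=0$ near $\partial X$. Here $P^*=P$, so the spinor $\kappa-2\sum_{k\geq2}\chi_k\psi_0q_k$ lies in the kernel of $P$ on $X$. It vanishes near $T_1$, hence everywhere. Looking near $T_k$ we find $q_k=0$, and then $\kappa=0$. The claim follows.

*Passage to smooth metrics.* Let $g_j'$ be the metrics of Theorem 4. Then $D_{g_j'}\to P$ in the norm of operators $W^{1,p}(X)\to L^p(X)$.

On a small ball about $\psi_0$, the map $\psi\mapsto(D_{g_j'}\psi,\mathcal Q(\psi))$ thus differs from a fixed surjective linear map by a map with small Lipschitz constant. Its value at $\psi_0$ tends to zero. Successive approximation (Graves' theorem) gives $\psi_j'\to\psi_0$ in $W^{1,p}(X)$ with
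$$
D_{g_j'}\psi_j'=0,\qquad\mathcal Q(\psi_j')=0 .
$$
These spinors are smooth in the interior of $X$. They converge uniformly because $p>n$. By elliptic estimates they converge in $C^\infty_{\rm loc}$ on the interior of $X\setminus\overline O$.

*Gluing.* If $n=3$, the triple of $\psi_j'$ is closed by Lemma 1. Its integrals over the tori parallel to $T_2,\dots,T_N$ vanish. By Stokes' theorem the same holds for $T_1$.

In both dimensions, Proposition 5 now applies on each component of $\{2r_0\le r\le3r_0\}$. It joins $(g_0,\psi_0)$ on the inside to $(g_j',\psi_j')$ on the outside. The resulting pairs $(g_j,\psi_j)$ have the required properties. ∎

## Appendix A. Proof of Proposition 10

All estimates are on $\mathcal C$ and are uniform for small $|\varepsilon|$.

**An approximate solution.** Choose $h\in C_c^\infty((-2,2))$ with $h=-t^2$ on $[-1,1]$. Sum the formal harmonic series
$$
\sum_{k\ge0}\frac{(-1)^kr^{2k}}{4^k(k!)^2}\,h^{(2k)}(t)
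$$
by Borel's method, inserting cut-offs in $r$ into the terms with $k\ge2$. The sum $\tilde h$ is smooth. It equals $\frac12r^2-t^2$ for $|t|\le1$ and vanishes for $|t|\ge2$. Its Laplacian is flat along the axis.

Put $\phi_\varepsilon=\nabla(u_0+\varepsilon\tilde h)$ and $\lambda=|\phi_\varepsilon|$. Since
$$
\phi_\varepsilon=\nabla u_0+\varepsilon h'(t)\mathbf k+O(\varepsilon r),
$$
we have $\lambda\ge r/2$.

Let $\mathsf K$ be the homotopy operator of the radial retraction onto the axis. On forms of degree at least two, $d\mathsf K+\mathsf Kd=\mathrm{Id}$. Take $\chi(r)$ equal to $1$ for $r\le\frac12$ and to $0$ for $r\ge1$, and define closed triples
$$
\omega^\varepsilon=\omega(\phi_0)+d\Big(\chi\,\mathsf K\big(\omega(\phi_\varepsilon)-\omega(\phi_0)\big)\Big).
$$
For $r\le\frac12$ we have $\omega^\varepsilon=\omega(\phi_\varepsilon)-\mathsf Kd\omega(\phi_\varepsilon)$. By Lemma 1, the difference $\omega^\varepsilon-\omega(\phi_\varepsilon)$ is therefore flat along the axis. It is also $O(\varepsilon)$ in $C^\infty$. Outside the set
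$$
\Sigma=\{r\le1,\ |t|\le2\}\setminus\{r<\tfrac12,\ |t|<1\},
$$
the triple $\omega^\varepsilon$ is that of $\nabla u_0$ or of $\nabla Q_\varepsilon$.

**Uniform freeness.** For a unit vector $\mathbf n\in\mathbb R^3$, consider the harmonic spinor $\mathbf n+\nabla u_0$. It is analytic, and the complement of its zero set is connected. Its blow-downs converge to $\nabla u_0$. By Proposition 2 and Lemma 12, it is free wherever it is non-zero, and in particular at the origin. By compactness, one value of $k$ in (2.3) works for all $\mathbf n$. Let $\mathcal J$ be the compact set of the relevant finite jets, at the origin, of the triples of these spinors.

For $p$ off the axis, let
$$
a(\varepsilon,p)=\big(\lambda^{j-2}\nabla^j\omega^\varepsilon\big)_j(p)
$$
be the corresponding jet of the rescaled triple $\xi\mapsto\lambda(p)^{-2}\omega^\varepsilon(p+\lambda(p)\xi)$. The jet of $\lambda(p)^{-1}\phi_\varepsilon(p+\lambda(p)\xi)$ differs by $O(\varepsilon)$ from that of $\mathbf n+\nabla u_0(\xi)$, where $\mathbf n=\phi_\varepsilon(p)/\lambda(p)$. Hence $a$ stays within $O(\varepsilon)$ of $\mathcal J$.

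In particular $\omega^\varepsilon$ is positive off the axis. Also, $\nabla Q_\varepsilon$ is free at some points, and so on all of $\mathbb R^3\setminus\{0\}$ by Lemma 12(b).

Since $\omega(\phi_\varepsilon)$ is quadratic in the smooth map $\phi_\varepsilon$, derivatives of order $j$ in $(\varepsilon,p)$ satisfy
$$
|\partial^j\lambda^s|\le C_{j,s}\lambda^{s-j},\qquad|\partial^ja|\le C_j\lambda^{-j}. \tag{A.1}
$$

**Correction of the error.** In the half-plane $\{r\geq0\}$ of the variables $(r,t)$, choose a smooth compact disc which contains $\Sigma$, lies in $\mathcal C$, and misses the origin. Let $U$ be its product with the circle of polar angles. Let $\mathcal F$ be as in Section 4.4, using Cartesian components. Elements of $\mathcal F$ extend by zero to smooth sections on $\mathbb R^3$ which are flat along the axis.

The distance $\tau$ to $\partial U$ satisfies $\tau\le r\le2\lambda$. By Taylor's formula,
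$$
\|\tau^{-i}\partial^jv\|_{C^0}\le C\|v\|_{C^{i+j}}\qquad(v\in\mathcal F). \tag{A.2}
$$
By (A.1) and (A.2), Cartesian derivatives and multiplication by powers of $\lambda$ are tame on $\mathcal F$.

Let $G$ be smooth near $\mathcal J$. A derivative of order $j$ of $G(a+v)-G(a)$ is bounded by a sum of products of derivatives of $a$ and of $v$. Each product has total order $j$ and contains at least one factor coming from $v$. By (A.1), (A.2) and interpolation, it is at most $C\|v\|_{C^j}$ when $\|v\|_{C^0}$ is small.

The same argument applies to $G(a+v)f$ with $f\in\mathcal F$, and to derivatives in $v$ and $\varepsilon$. Each derivative in $\varepsilon$ costs one more order. So all these maps are smooth tame.

The map
$$
(\varepsilon,v)\longmapsto\big(\varepsilon,\ F(\omega^\varepsilon+dv)-F(\omega^\varepsilon)\big)
$$
is composed of such maps, because $F$ equals $\lambda$ times a smooth function of the rescaled jet. Let $a_v$ be the rescaled jet of $\omega^\varepsilon+dv$. Applying (4.3) at each point to the rescaled operator gives the right inverse
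$$
f\longmapsto\sum_{|\alpha|\le k}(-\partial)^\alpha\big(\lambda^{2+|\alpha|}G_\alpha(a_v)^*f\big)
$$
of $L$. It is of the same kind. The Nash–Moser theorem therefore applies near $(0,0)$.

By Lemma 1, $F(\omega(\phi_\varepsilon))=4\langle D\phi_\varepsilon,\phi_\varepsilon\rangle\mathrm{vol}=0$, since $D\phi_\varepsilon$ is real and $\phi_\varepsilon$ is imaginary. It follows that $F(\omega^\varepsilon)$ is flat along the axis, is supported in $\Sigma$, and tends to zero in $\mathcal F$. We obtain $v_\varepsilon\to0$ in $\mathcal F$ with $F(\omega^\varepsilon+dv_\varepsilon)=0$.

**The metric.** Let $\tilde\phi_\varepsilon=\nabla(u_0+\varepsilon\chi\tilde h)$, so that $|\tilde\phi_\varepsilon|\ge r/2$. The difference between $\omega^\varepsilon+dv_\varepsilon$ and $\omega(\tilde\phi_\varepsilon)$ is flat along the axis and tends to zero in $C^\infty$. It vanishes near the origin and outside a compact subset of $\mathcal C$.

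Off the axis there is a unique orientation-preserving automorphism $A_\varepsilon$ of the tangent bundle which carries $\omega(\tilde\phi_\varepsilon)$ to $\omega^\varepsilon+dv_\varepsilon$. By the lower bound on $|\tilde\phi_\varepsilon|$, the difference $A_\varepsilon-\mathrm{Id}$ extends smoothly across the axis and has all the properties just listed.

Transport the Euclidean metric and the spinor $\tilde\phi_\varepsilon$ by $A_\varepsilon$. We get a smooth metric and a smooth spinor with triple $\omega^\varepsilon+dv_\varepsilon$. By Lemma 1 the spinor is harmonic off the axis, and hence everywhere. Properties 1 and 2 hold by construction. ∎
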